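\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\title[Inverse scattering without phase]{Inverse scattering without phase at a fixed energy on the square lattice and in ${\bf R}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether the differential cross section at one energy determines a real, compactly supported potential up to translation. On the lattice ${\bf Z}^d$, $d\geq3$, we prove this for all potentials in a given box outside an algebraic hypersurface. In ${\bf R}^3$, we prove it for a residual set of smooth potentials in a ball, among all bounded potentials supported in a ball of that size. We also prove it for every radial potential, among all bounded potentials of compact support. No smallness is assumed, and no reference scatterer is used.
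\end{abstract}

\maketitle

\section{Introduction}

\subsection{The phase problem}
We consider $H_V=H_0+V$ in two models. In the {\it discrete model}, $H_0$ acts on $\ell^2({\bf Z}^d)$, $d\geq3$, by
$$
(H_0f)(n)=\frac d2f(n)-\frac14\sum_{|m-n|=1}f(m).
$$
Its symbol is $h(\xi)=\frac12(d-\sum_j\cos\xi_j)$, and we fix an energy $\lambda\in(0,d)\setminus{\bf Z}$. In the {\it continuous model}, $H_0=-\Delta$ on ${\bf R}^3$, $h(\xi)=\xi\cdot\xi$, and we fix $\lambda>0$. All potentials are subject to the following condition.

\medskip
\noindent{\bf (A)} {\it $V$ is real-valued, bounded and compactly supported.}
\medskip

Let $M$ be the real Fermi surface $\{h=\lambda\}$, and put $G^\pm=(H_0-\lambda\mp i0)^{-1}$ and $e_\xi(x)=e^{i\xi\cdot x}$. By the limiting absorption principle and the absence of embedded eigenvalues, $1+G^\pm V$ is invertible on bounded functions (for the lattice, see \cite{IsKo}, \cite{IsMo1}). The {\it scattering amplitude} is
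$$
A_V(\xi,\eta)=\langle e_{-\xi},t_V^+e_\eta\rangle,\qquad t_V^\pm=V(1+G^\pm V)^{-1},\qquad \xi,\eta\in M,
$$
where $\langle f,g\rangle$ is the sum or the integral of $fg$. We regard $A_V$ also as an integral operator on $L^2(M;dM/|\nabla h|)$. The S-matrix $S_V=1-i(2\pi)^{1-d}A_V$ is unitary.

The amplitude at one energy determines the potential. Isozaki-Morioka \cite{IsMo2} proved this on the lattice when $M$ is convex; see \cite{AIM} for extensions. In ${\bf R}^3$ it goes back to \cite{SyUh}, \cite{Na}, \cite{No88}. We use it in the following form, which is contained in \cite[Theorem 1.1]{UhVa}:
\begin{equation}\label{withphase}
\text{if $V$ and $W$ satisfy (A) and $A_V=A_W$, then $V=W$.}
\end{equation}

A scattering experiment, however, measures only the differential cross section, which is $|A_V|^2$ up to a known factor. Whether this suffices is a classical problem (\cite[Chapter X]{ChSa}). A translation of $V$ does not change $|A_V|$. There is a second ambiguity which unitarity cannot detect: the {\it conjugate amplitude} $-\overline{A_V}$ has the same modulus and also defines a unitary S-matrix.

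\subsection{Main results}
We allow a limited aperture and an unknown normalization. Namely, we write $|A_W|\sim|A_V|$ if $|A_W|=\kappa|A_V|$ on a nonempty open subset of $M\times M$ for some constant $\kappa>0$.

\begin{theorem}\label{ThmLattice}
Consider the discrete model, and let $\Omega=\{1,\dots,N\}^d$, $N\geq3$. There is a nonzero polynomial $P$ on ${\bf R}^\Omega$ with the following property. If $\supp V\subset\Omega$ and $P(V)\neq0$, then every $W$ satisfying {\rm (A)} and $|A_W|\sim|A_V|$ is a translate of $V$.
\end{theorem}

An exceptional set is necessary. The potentials $v\delta_0$ and $v'\delta_0$ have the same cross section whenever $1/v+1/v'=-2\re\,(G^+\delta_0)(0)$.

For the continuous model, let $B$ be the open unit ball; other balls are obtained by scaling. Let $X$ be the Fr\'echet space of real $C^\infty$-functions on ${\bf R}^3$ supported in $\overline B$.

\begin{theorem}\label{ThmGeneric}
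There is a residual set of $V\in X$ with the following property. Let $W$ satisfy {\rm (A)} and $|A_W|\sim|A_V|$.\\
\noindent(1) If $W$ is supported in a closed ball of radius $1$, then $W$ is a translate of $V$.\\
\noindent(2) In general, either $W$ is a translate of $V$, or $A_W=-e^{-ia\cdot(\xi-\eta)}\overline{A_V}$ for some $a\in{\bf R}^3$. Hence there are at most two such $W$ up to translation.
\end{theorem}

The third theorem needs no genericity.

\begin{theorem}\label{ThmRadial}
Consider the continuous model.\\
\noindent(1) Let $V_s$, $0\leq s\leq1$, be a continuous path of real potentials in $L^\infty$, supported in a fixed compact set. If $|A_{V_s}|$ is independent of $s$, then each $V_s$ is a translate of $V_0$.\\
\noindent(2) Let $V$ and $W$ satisfy {\rm (A)} and $|A_W|\sim|A_V|$. If $V$ is radial, then $W$ is a translate of $V$.
\end{theorem}

We do not know whether Theorem \ref{ThmGeneric} holds for every $V\in X$, nor whether the second alternative in its part (2) can occur.

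\subsection{The plan of the proof}
The amplitude extends holomorphically to the complex Fermi surface. If its zero set there is irreducible, the cross section determines this set up to complex conjugation. Reciprocity and unitarity then leave only the two ambiguities described above. The common part of this argument is in \S2, and the lattice is treated in \S3.

In ${\bf R}^3$ the zero set is transcendental. In \S4 we prove that it is generically irreducible, by surrounding the potential with very weak scatterers which govern the zeros near infinity. In \S5 we exclude the conjugate amplitude by a Carleman estimate. This step depends on multiple scattering, since in the Born approximation the conjugate amplitude belongs to $-V(-x)$. For radial potentials the zero set has infinitely many components, and \S6 uses complex angular momentum instead.

\subsection{Remarks for references}
Newton \cite{New} and Martin \cite{Mar} recovered a rotation invariant amplitude, up to its conjugate, from its modulus and unitarity under a smallness condition. Crichton \cite{Cr} found further ambiguities for polynomial amplitudes. Itzykson-Martin \cite{ItMa} studied entire amplitudes, and our comparison of the orders of the real and imaginary parts in \S6 is their idea.

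Global uniqueness is known for other kinds of phaseless data. These involve near fields on an interval of energies \cite{Kl}, known background scatterers \cite{No16}, or superpositions of two incident waves \cite{XZZ}. On the lattice, Novikov-Sharma \cite{NoSh} recover the phase from the modulus of the total wave. We know of no earlier uniqueness theorem for large non-radial potentials from the cross section at one energy alone.

The use of irreducibility comes from Fourier phase retrieval \cite{BrSo}, \cite{Ha}, as does the idea of enforcing it by extra points in the support \cite{FBD}. The division argument of \S3 is that of the Rellich type theorems in \cite{ShVa}, \cite{IsMo1}. The Carleman estimate of \S5 is of the type used in \cite{BuUh}.

\subsection{Notation}
We write $C,c$ for positive constants. The space $\mathcal P$ consists of the finite linear combinations of $e_\eta$, $\eta\in M$. We put $\Gamma=G^++G^-$. A holomorphic function is called {\it prime} if its zero set is a nonempty irreducible hypersurface, along which it vanishes to first order.

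\section{Scattering amplitudes}

\subsection{Symmetries and unitarity}
The operators $t_V^\pm$ are symmetric for $\langle\cdot,\cdot\rangle$, and their kernels are complex conjugate to each other. In particular we have the reciprocity relation
\begin{equation}\label{recip}
A_V(\xi,\eta)=A_V(-\eta,-\xi).
\end{equation}
The amplitude of $V(\cdot-a)$ is $e^{-ia\cdot(\xi-\eta)}A_V$, and that of $V(-\,\cdot)$ is $A_V(-\xi,-\eta)$. For potentials supported in a fixed compact set, $t_V^\pm=V+O(\|V\|_\infty^2)$ is real analytic in $V$. On the lattice it is rational in $V$.

We shall use the condition
\begin{equation}\label{twoeig}
\text{the operators $A_V$ and $A_V^2$ are linearly independent.}
\end{equation}

\begin{lemma}\label{LemConst}
Assume (\ref{twoeig}). Let $b\in{\bf C}\setminus\{0\}$, and let $a\in{\bf Z}^d$ or $a\in{\bf R}^3$ according to the model.\\
\noindent(1) If $A_W=be^{-ia\cdot(\xi-\eta)}A_V$, then $b=1$.\\
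\noindent(2) If $A_W=-be^{-ia\cdot(\xi-\eta)}\overline{A_V}$, then $b=1$, and the S-matrix of $W(a-\cdot)$ is $S_V^{-1}$.
\end{lemma}

Proof. An amplitude is a compact normal operator. By unitarity, the reciprocals of its nonzero eigenvalues lie on the line $\im z=(2\pi)^{1-d}/2$. The same holds for $-\overline{A_V}$. By (\ref{twoeig}), $A_V$ has two distinct nonzero eigenvalues. In both cases, therefore, multiplication by $1/b$ sends two points of this line into the line, and $b=1$. In case (2), the amplitude of $W(a-\cdot)$ is $-\overline{A_V(-\xi,-\eta)}=-\overline{A_V(\eta,\xi)}$, so its S-matrix is $S_V^*$. \qed\begin{lemma}\label{LemInverse}
Suppose $S_W=S_V^{-1}$. For $u_0\in\mathcal P$, put
$$
u=(1+G^-V)^{-1}u_0,\qquad w=(1+G^+W)^{-1}u_0,\qquad f=Vu+Ww.
$$
Then $\langle e_{-\xi},f\rangle=0$ for $\xi\in M$, and $w=u+\Gamma Vu-G^+f$.
\end{lemma}

Proof. The assumption means that $\langle e_{-\xi},t_W^+e_\eta\rangle=-\langle e_{-\xi},t_V^-e_\eta\rangle$, which is the first assertion. The second follows from $u+G^-Vu=w+G^+Ww$. \qed

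\subsection{The complex Fermi surface}
Let $Q$ be the set $\{h=\lambda\}$ in $({\bf C}/2\pi{\bf Z})^d$ or in ${\bf C}^3$. It is a connected complex manifold (for the lattice, see Lemma \ref{LemFermi}), and $M$ is a totally real submanifold of maximal dimension. Hence a holomorphic function on $Q$ is determined by its values on any subset of $M$ of positive measure.

The amplitude extends holomorphically to $Q\times Q$. So does its conjugate, by the formula $\overline{A_V}(\xi,\eta)=\overline{A_V(\bar\xi,\bar\eta)}$. Thus $|A_W|\sim|A_V|$ implies
\begin{equation}\label{product}
A_W\overline{A_W}=\kappa^2A_V\overline{A_V}\quad\text{on}\quad Q\times Q.
\end{equation}

\begin{lemma}\label{LemDiv}
Suppose that $|A_W|\sim|A_V|$, $\eta\in M$, and $A_V(\cdot,\eta)$ is prime. Then $A_W(\cdot,\eta)$ has the same divisor as $A_V(\cdot,\eta)$ or as $\overline{A_V}(\cdot,\eta)$.
\end{lemma}

Proof. For this $\eta$, the divisor of the right-hand side of (\ref{product}) has two components, counted with multiplicity. The two factors on the left-hand side have equally many components. Hence each has exactly one. \qed

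\section{The square lattice}

\subsection{The Fermi variety}
In the variables $z_j=e^{-i\xi_j}$, $Q$ is the hypersurface $\sum_j(z_j+z_j^{-1})=2d-4\lambda$ in $({\bf C}^*)^d$, and $A_V(\cdot,\eta)$ is a Laurent polynomial.

\begin{lemma}\label{LemFermi}
$Q$ is smooth and connected. A regular function without zeros on $Q$ is of the form $bz^a$, $b\in{\bf C}$, $a\in{\bf Z}^d$.
\end{lemma}

Proof. At a singular point every $z_j$ is $\pm1$, which forces $\lambda\in{\bf Z}$. On each proper face of the Newton polytope, the exponents of the defining polynomial are affinely independent. Thus $Q$ is non-degenerate. For such a hypersurface, the restriction $H^i(({\bf C}^*)^d;{\bf C})\to H^i(Q;{\bf C})$ is bijective for $i\leq d-2$ (\cite[\S3]{DaKh}). Taking $i=0$, we see that $Q$ is connected.

Let $f$ be regular and without zeros. Taking $i=1$, we see that $df/f$ is cohomologous to some $\sum a_j\,dz_j/z_j$. Fix $z_3$ large and $z_4=\dots=z_d=1$. Let $z_1$ run over the unit circle, and let $z_2$ be the root at a bounded distance from $-z_3$. Only $z_1$ winds around $0$ along this loop, so $a_1\in{\bf Z}$. By symmetry, $a\in{\bf Z}^d$.

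It follows that $fz^{-a}$ has a holomorphic logarithm. On the normalization of any algebraic curve in $Q$, it then has neither zeros nor poles at the punctures. Hence it is constant. \qed

\subsection{Layers}
Let $\ell(n)=n_1+\dots+n_d$, and call the level sets of $\ell$ {\it layers}. If $\phi\neq0$ is finitely supported, let ${\rm top}\,\phi$ be the sum of $\phi(n)z^n$ over the highest layer meeting $\supp\phi$. The support of $(H_W-\lambda)\phi$ reaches one layer higher and one layer lower than that of $\phi$, and
\begin{equation}\label{top}
{\rm top}\,(H_W-\lambda)\phi=-\tfrac14(z_1+\dots+z_d)\,{\rm top}\,\phi.
\end{equation}
The Newton polytope of the right-hand side has dimension $d-1$. Therefore {\it it has at least three terms}.

\begin{lemma}\label{LemLayer}
Let $W$ satisfy {\rm (A)}, and put $\mathcal S_W=(1+G^+W)^{-1}\mathcal P$.\\
\noindent(1) If $f$ is finitely supported and $\langle f,w\rangle=0$ for all $w\in\mathcal S_W$, then $f=(H_W-\lambda)\phi$ with $\phi$ finitely supported.\\
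\noindent(2) The values of $w\in\mathcal S_W$ on a finite subset of a layer can be prescribed arbitrarily.\\
\noindent(3) The assertion (\ref{withphase}) holds for every $\lambda\in(0,d)\setminus{\bf Z}$.
\end{lemma}

Proof. (1) The function $g=(1+WG^+)^{-1}f$ is finitely supported, and $\sum g(n)z^n$ vanishes on $M$, hence on $Q$. It is thus divisible by $h-\lambda$, that is, $g=(H_0-\lambda)\phi$ with $\phi$ finitely supported. Then $f=g+WG^+g=(H_W-\lambda)\phi$.

(2) A nonzero function $(H_W-\lambda)\phi$ cannot be supported in one layer. The assertion follows from (1) by duality.

(3) We have $t_V^+-t_W^+=(1+WG^+)^{-1}(V-W)(1+G^+V)^{-1}$. If $A_V=A_W$, then (1) applies to $f=(V-W)u$ for every $u\in\mathcal S_V$. If $V\neq W$, then by (2) we can choose $u$ so that ${\rm top}\,f$ is a monomial. This contradicts (\ref{top}). \qed

\medskip
Let $p=(N,\dots,N)$, the only point of $\Omega$ in its highest layer.

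\begin{lemma}\label{LemLatTwin}
Let $\supp V\subset\Omega$ and $V(p)\neq0$. Put $u=(1+G^-V)^{-1}u_0$, and suppose that the functionals
\begin{equation}\label{functionals}
u_0\mapsto u(p),\qquad u_0\mapsto(\Gamma Vu)(p)
\end{equation}
are linearly independent on $\mathcal P$. Then no $W$ satisfying {\rm (A)} has $S_W=S_V^{-1}$.
\end{lemma}

Proof. Suppose that $W$ exists, and let $m$ be the maximum of $\ell$ on $\supp V\cup\supp W$. By Lemma \ref{LemInverse} and Lemma \ref{LemLayer} (1), there is a finitely supported $\phi$ such that
$$
Vu+Ww=(H_0-\lambda)\phi,\qquad w=u+\Gamma Vu-\phi.
$$
Here $\phi$ is supported in $\{\ell\leq m-1\}$.

Suppose $W(n)\neq0$, $\ell(n)=m$ and $n\neq p$. Choose $u_0$ so that $w=\delta_n$ on $\supp W\cap\{\ell=m\}$. Then ${\rm top}\,(Vu+Ww)$ has one or two terms, contrary to (\ref{top}).

Hence $m=\ell(p)$, and $W$ vanishes on this layer except possibly at $p$. Using (\ref{top}) again, we get $V(p)u(p)+W(p)w(p)=0$ for all $u_0$. Since $\phi(p)=0$, this reads
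$$
(V(p)+W(p))\,u(p)+W(p)\,(\Gamma Vu)(p)=0.
$$
The independence gives $V(p)=0$, a contradiction. \qed

\subsection{Proof of Theorem \ref{ThmLattice}}
The monomials $z^n$, $n\in\Omega$, embed $Q$ in a projective space. By Bertini's theorem, a general hyperplane section of a smooth irreducible quasi-projective variety of dimension at least $2$ is smooth and irreducible (\cite[Th\'eor\`eme 6.3]{Jo}). Thus there is a nonzero polynomial $P_0$ on ${\bf C}^\Omega$ such that $\sum\rho(n)z^n$ is prime on $Q$ if $P_0(\rho)\neq0$.

Fix $\eta_0\in M$. We impose three conditions on $V\in{\bf R}^\Omega$. Each is implied by the non-vanishing of a rational function of $V$ which is not identically zero.

\smallskip
(i) $P_0(t_V^+e_{\eta_0})\neq0$. This function is not identically zero, because $t_V^+e_{\eta_0}=Ve_{\eta_0}+O(\|V\|_\infty^2)$ has an invertible differential at $0$.

(ii) The condition (\ref{twoeig}). It holds for $V=\epsilon(\delta_m-\delta_n)$, $m\neq n$, and small $\epsilon\neq0$. Indeed, $A_V/\epsilon$ tends to a nonzero self-adjoint operator of trace zero.

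(iii) $V(p)\neq0$, and the functionals (\ref{functionals}) are independent. To see that the latter is possible, note that the convolution kernel $\Gamma(n)$ has the symmetries of the cube, and $(H_0-\lambda)\Gamma=2\delta_0$. Suppose it vanished at $(1,0,\dots,0)$, $(2,0,\dots,0)$ and $(1,1,0,\dots,0)$. The equation at the first of these points would give $\Gamma(0)=0$, and the equation at $0$ would then fail. Hence $\Gamma(p-n)\neq0$ for some $n\in\Omega\setminus\{p\}$. The functionals are independent for $V=\epsilon\delta_n$ and small $\epsilon\neq0$.

\smallskip
Let $P$ be the product of the squared moduli of the three numerators. Suppose that $P(V)\neq0$ and $|A_W|\sim|A_V|$. For $\eta\in M$ near $\eta_0$, the function $A_V(\cdot,\eta)$ is prime. By Lemmas \ref{LemDiv} and \ref{LemFermi},
$$
A_W(\xi,\eta)=b(\eta)e^{-ia\cdot\xi}F(\xi,\eta),
$$
where $a\in{\bf Z}^d$ and $F\in\{A_V,-\overline{A_V}\}$ may depend on $\eta$. One pair $(a,F)$ occurs on a set of $\eta$ of positive measure. For this pair, the rational function $e^{ia\cdot(\xi-\eta)}A_W/F$ on $Q\times Q$ is independent of $\xi$. By (\ref{recip}) it is constant. Lemmas \ref{LemConst} and \ref{LemLatTwin} show that this constant is $1$ and that $F=A_V$. By Lemma \ref{LemLayer} (3), $W=V(\cdot-a)$. \qed

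\section{Zeros of the amplitude in ${\bf R}^3$}

From now on, we consider the continuous model. On $Q=\{\xi\cdot\xi=\lambda\}$ we have
$$
\re\xi\cdot\im\xi=0,\qquad|\re\xi|^2=\lambda+|\im\xi|^2.
$$
We put $Q(a,b)=\{\xi\in Q\,;\,a\leq|\im\xi|\leq b\}$. Differentials are taken along $Q$ and measured in the metric induced from ${\bf C}^3$. Since $Q$ is asymptotically flat, Cauchy's estimates hold uniformly on its unit balls near infinity.

\subsection{Exponential sums}
Let $\Pi\subset{\bf R}^3$ be a convex polytope with nonempty interior whose facets are triangles. Let $v_j$ be its vertices, and take constants $c_j\neq0$. We put
\begin{equation}\label{expsum}
g(\xi)=\sum_jc_je^{-i\xi\cdot v_j},\qquad\mu(\xi)=\max_je^{\im\xi\cdot v_j}.
\end{equation}
Note that $\log\mu$ is Lipschitz continuous.

\begin{lemma}\label{LemTrans}
We have $|g|+|dg|\geq c\mu$ outside a compact subset of $Q$.
\end{lemma}

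Proof. Otherwise $(|g|+|dg|)/\mu\to0$ along a sequence $\xi\to\infty$. Passing to a subsequence, we may assume that
$$
\xi/|\im\xi|\to\theta=\omega'+i\omega,\qquad c_je^{-i\xi\cdot v_j}/\mu(\xi)\to b_j,
$$
where $\omega',\omega$ are orthogonal unit vectors. The $b_j$ are not all zero. If $b_j\neq0$, then $v_j$ lies in the face of $\Pi$ on which $\omega\cdot x$ is maximal. In the limit we get $\sum b_j=0$ and $\sum b_jv_j=s\theta$ for some $s\in{\bf C}$. Taking the scalar product with $\omega$ gives $s=0$. This is impossible, since the vertices of a face are affinely independent. \qed

\begin{lemma}\label{LemConn}
There are $\epsilon,t_0>0$, depending on $g$, with the following property. Let $t\geq t_0$, let $f$ be holomorphic on $Q$, and suppose that
\begin{equation}\label{close}
|f-g|<\epsilon\mu\quad\text{on}\quad Q(t/4,4t).
\end{equation}
Then $f$ has a zero, and all its zeros with $|\im\xi|=t$ lie in one connected component of $\{f=0,\ df\neq0\}$.
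\end{lemma}

Proof. We choose in turn a small $\delta$, a large $L$, a small $\epsilon$ and a large $t_0$.

\smallskip
\noindent{\bf 1st step.} Let $\mathcal N=\{\xi\in Q(t/2,2t)\,;\,|g|<\delta\mu\}$. By Cauchy's estimate, $|df-dg|\leq C\epsilon\mu$ on $Q(t/3,3t)$. Hence Lemma \ref{LemTrans} holds there for $f$, with $c/2$ in place of $c$.

Let $Y$ be the vector field of least length with $df(Y)=-f$. Along its flow $f$ decays like $e^{-s}$, and $|Y|=|f|/|df|$. If $\delta$ is small and $\epsilon<\delta$, an orbit starting in $\mathcal N$ has length at most $C\delta$ and stays where $|df|\geq c\mu/4$. As $s\to\infty$, the flow converges uniformly to a continuous map from $\mathcal N$ to $\{f=0,\ df\neq0\}$, which fixes the zeros of $f$. It therefore suffices to show that
$$
Z=\{\xi\in Q\,;\,|\im\xi|=t,\ |g|\leq\epsilon\mu\}
$$
is nonempty and lies in one path component of $\mathcal N$.

\smallskip
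\noindent{\bf 2nd step.} Call $v_j$ {\it active} at $\xi$ if $e^{\im\xi\cdot v_j}\geq e^{-L}\mu(\xi)$. If $|\im\xi|=t$ is large, the active vertices lie in a common facet. Put $\delta_1=3e^{-L}\sum|c_j|$. For a facet $\Phi$, let $J_\Phi$ be the set of $\xi\in Q$ with $|\im\xi|=t$ and $|g|\leq\delta_1\mu$ at which the three vertices of $\Phi$ are active. We claim that $J_\Phi$ lies in one path component of $\mathcal N$.

Let $\nu$ be the outer unit normal of $\Phi$, and write $\xi=\zeta+\xi_\nu\nu$ with $\zeta\cdot\nu=0$. On $J_\Phi$ we have
\begin{equation}\label{region}
|\im\zeta|+\big||\re\zeta|-t\big|\leq K,\qquad\xi_\nu=i\sqrt{\zeta\cdot\zeta-\lambda}=it+O(1),
\end{equation}
with $K$ independent of $t$. For any fixed $K$ and large $t$, $\zeta\in{\bf C}^2$ is a coordinate on the region (\ref{region}). There $|\im\xi|=t+O(1)$, and
$$
|g(\xi)|/\mu(\xi)=|g_\Phi(\zeta)|/\mu_\Phi(\zeta)+o(1),\qquad t\to\infty,
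$$
where $g_\Phi$ and $\mu_\Phi$ are defined by (\ref{expsum}) using only the vertices of $\Phi$.

Let $\Sigma=\{g_\Phi=0\}\subset{\bf C}^2$. By affine independence, $|g_\Phi|+|dg_\Phi|\geq c\mu_\Phi$ on ${\bf C}^2$. The flow of the 1st step, applied to $g_\Phi$, takes each point of $J_\Phi$ to $\Sigma$ along a path of length at most $C\delta_1$. Here $C$ is independent of $L$, so this path lies in $\mathcal N$ when $L$ is large.

In suitable affine coordinates, $\Sigma$ is the curve $1+e^{s_1}+e^{s_2}=0$. This is a ${\bf Z}^2$-covering of ${\bf C}\setminus\{0,-1\}$. It is connected, because the loops around $0$ and $-1$ generate the covering group. This group is a lattice of real translations of $\zeta$. It acts on each set $\Sigma\cap\{|\im\zeta|\leq K\}$ with compact quotient.

Take two points of $\Sigma$ in a region (\ref{region}). We can join them by a chain of lattice translates of the first point, following the circle $|\re\zeta|=t$, with steps bounded independently of $t$. By compactness and connectedness, consecutive points of the chain are joined in $\Sigma$ by arcs of bounded length. The resulting path stays in a region (\ref{region}) with a larger fixed $K$. Hence it lies in $\mathcal N$ for large $t$. This proves the claim.

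\smallskip
\noindent{\bf 3rd step.} At a point of $Z$ at least two vertices are active. If three are, the point belongs to some $J_\Phi$. Suppose that exactly $v_i,v_j$ are active. They span an edge of $\Pi$.

Rotate $\xi$ about the real axis parallel to $v_i-v_j$. This preserves $Q$, $|\im\xi|$, and the quotient of the two corresponding terms of $g$. Until a third vertex becomes active, $v_i$ and $v_j$ therefore remain active, and
$$
|g|\leq\Big(\epsilon+2e^{-L}\sum_k|c_k|\Big)\mu\leq\delta_1\mu.
$$
Meanwhile, up to $O(1/t)$, the vector $\im\xi/t$ moves along the arc of outer normals to the edge. This arc ends at the normals of the two facets $\Phi,\Phi'$ containing the edge. Thus the two senses of rotation join our point in $\mathcal N$ to $J_\Phi$ and to $J_{\Phi'}$.

Finally, every edge has such a point of $Z$. Take $\im\xi$ of length $t$, with direction near the midpoint of the arc, so that the two terms have equal moduli. Then turn $\re\xi$ in the plane orthogonal to $\im\xi$ until they cancel. Since any two facets are linked by a chain of adjacent facets, the lemma follows. \qed

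\subsection{Generic irreducibility}

\begin{theorem}\label{ThmPrime}
Fix $\eta\in M$. For $V$ in a residual subset of $X$, the function $f=A_V(\cdot,\eta)$ is prime on $Q$. Moreover, it satisfies no estimate
\begin{equation}\label{type}
|f(\xi)|\leq Ce^{|\im\xi|+a\cdot\im\xi},\qquad\xi\in Q,
\end{equation}
with $a\in{\bf R}^3\setminus\{0\}$.
\end{theorem}

Proof. For an integer $k\geq2$, let $O_k$ be the set of $V\in X$ for which there are a sum $g$ as in (\ref{expsum}), $t>\max(k,t_0(g))$ and $\tau>0$ such that:

(i) $f/\tau$ satisfies (\ref{close}) with $\epsilon=\epsilon(g)$;

(ii) for each unit vector $\omega$, there is $\xi\in Q$ with $|\im\xi-t\omega|<2$ and $|f(\xi)|>e^{(1-1/k)t}$.

By compactness, $O_k$ is open. To prove that it is dense, let $V_0\in X$ be supported in $\{|x|\leq\rho\}$, $\rho<1$. Such potentials are dense in $X$. The function $\psi=(1+G^+V_0)^{-1}e_\eta$ is real analytic and not identically zero for $|x|>\rho$. We can therefore choose $\Pi\subset B$, with triangular facets, such that all $c_j=\psi(v_j)$ are nonzero and $\Pi$ contains $\{|x|\leq\rho'\}$ for some $\rho'>\max(\rho,1-1/k)$. Then $\mu(\xi)\geq e^{\rho'|\im\xi|}$.

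Take $\phi\in C_0^\infty({\bf R}^3)$ with $\phi\geq0$ and $\int\phi=1$, and put
$$
V(x)=V_0(x)+\tau\sum_jt^6\phi\big(t^2(x-v_j)\big),\qquad\tau=t^{-K}.
$$
Given $m$, we have $V\to V_0$ in $C^m$ as $t\to\infty$, provided $K>2m+6$. In particular $(1+G^+V)^{-1}e_\eta\to\psi$ uniformly on $\overline B$. On $Q(t/4,4t)$ we thus have
$$
f=O(e^{\rho|\im\xi|})+\tau\big(g+o(\mu)\big)=\tau\big(g+o(\mu)\big).
$$
This gives (i). By Lemma \ref{LemTrans} and Cauchy's estimate, each point with $|\im\xi|=t$ is within distance $1$ of a point where $|g|\geq c\mu$. This gives (ii) for large $t$. Hence $O_k$ is dense.

Let $V\in\bigcap_kO_k$. Property (ii) with $\omega=-a/|a|$ excludes (\ref{type}). Each irreducible component of the zero set of $f$ is connected and non-compact, so it meets $\{|\im\xi|=t\}$ for all large $t$. By (i) and Lemma \ref{LemConn}, there is exactly one component, and its multiplicity is one. \qed

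\subsection{Amplitudes with the same zeros}

\begin{lemma}\label{LemUnit}
Let $F_1,F_2$ be entire functions of exponential type on ${\bf C}^6$ which satisfy (\ref{recip}) on $Q\times Q$. Suppose that $|F_2|=\kappa|F_1|\not\equiv0$ on $M\times M$. Suppose also that $F_1(\cdot,\eta)$ and $F_2(\cdot,\eta)$ have the same divisor on $Q$ for all $\eta$ in a dense subset of a nonempty open subset of $M$. Then $F_2=be^{-ia\cdot(\xi-\eta)}F_1$ on $Q\times Q$, with $b\neq0$ and $a\in{\bf R}^3$.
\end{lemma}

Proof. The quadric $Q$ is simply connected. For the given $\eta$, we thus have $F_2=e^\varphi F_1$ with $\varphi$ holomorphic in $\xi\in Q$. We use the coordinates
$$
\xi=\frac{\sqrt\lambda}{z-w}\,\big(1-zw,\ i(1+zw),\ z+w\big).
$$
For fixed $w$, or fixed $z$, this is a complex line with affine parameter $1/(z-w)$. On such a line, $e^\varphi$ is an entire quotient of functions of order at most $1$, unless $F_1$ vanishes on the line. By Hadamard's theorem and continuity, $\varphi$ is affine on every line. That is,
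\begin{equation}\label{affine}
\partial_z^2\big((z-w)\varphi\big)=\partial_w^2\big((z-w)\varphi\big)=0.
\end{equation}
The local solutions of (\ref{affine}) are exactly the affine functions of $\xi$.

The equations (\ref{affine}) involve only derivatives of $\varphi=\log(F_2/F_1)$, which are meromorphic on $Q\times Q$. Hence they hold for all $\eta$. By (\ref{recip}), the same equations hold in the variable $\eta$. Consequently $F_2=e^\varphi F_1$ on $Q\times Q$, where
$$
\varphi=\varphi_0+p\cdot\xi+q\cdot\eta+\xi\cdot T\eta
$$
with a constant matrix $T$.

Now apply Hadamard's theorem on the lines $s\mapsto(\xi+s\theta,\eta+s\theta')$ contained in $Q\times Q$. We get $\theta\cdot T\theta'=0$ whenever $\theta\cdot\theta=\theta'\cdot\theta'=0$. Such vectors span ${\bf C}^3$, so $T=0$. Finally, (\ref{recip}) gives $q=-p$, and $|F_2|=\kappa|F_1|$ gives $\re p=0$. \qed

\section{Exclusion of the conjugate amplitude}

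The aim of this section is to show that $S_V^{-1}$ is generically not the S-matrix of a potential supported in $\overline B$. Fix $y\in\partial B$. For each $t>0$, fix $\zeta_t\in Q$ with $\im\zeta_t=ty$.

\subsection{A necessary condition}
We put
$$
\|w\|_t=\big\|e^{t(y\cdot x-1)/2}\big(t|w|+|\nabla w|\big)\big\|_{L^2(\partial B)}.
$$
Let $E_k$ be the set of $V\in X$ such that, for all $t\geq k$ and all $u\in(1+G^-V)^{-1}\mathcal P$,
\begin{equation}\label{necessary}
|\langle e_{-\zeta_t},Vu\rangle|\leq k\,t^{-3/2}e^t\,\|u+\Gamma Vu\|_t.
\end{equation}
This set is closed in $X$.

\begin{lemma}\label{LemCarleman}
Let $V\in X$. If $S_W=S_V^{-1}$ for some $W$ satisfying {\rm (A)} and supported in $\overline B$, then $V\in E_k$ for some $k$.
\end{lemma}

Proof. For $v\in H^2(B)$ and $s\geq1$, let $P_sv=(\Delta+s^2)v-2s\,y\cdot\nabla v$. Integrating the cross term by parts, we get
$$
\|P_sv\|^2_{L^2(B)}\geq4s^2\|y\cdot\nabla v\|^2_{L^2(B)}-Cs\int_{\partial B}\big(|\nabla v|^2+s^2|v|^2\big).
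$$
Moreover, $\|v\|_{L^2(B)}\leq C\|y\cdot\nabla v\|_{L^2(B)}+C\|v\|_{L^2(\partial B)}$.

Take $w$ and $f$ as in Lemma \ref{LemInverse}, and put $s=t/2$, $v=e^{s(y\cdot x-1)}w$. Then $P_sv=(W-\lambda)v$. For large $t$, we obtain $\|v\|_{L^2(B)}\leq Ct^{-1/2}\|w\|_t$. Since $\|e^{t(y\cdot x-1)/2}\|_{L^2(B)}\leq C/t$, the Schwarz inequality yields
$$
|\langle e_{-\zeta_t},Ww\rangle|\leq Ct^{-3/2}e^t\|w\|_t.
$$
The Fourier transform of $f$ vanishes on $M$, hence on $Q$. So the left-hand side equals that of (\ref{necessary}). By Rellich's lemma, $G^+f=0$ outside $\overline B$. Therefore the $C^1$-functions $w$ and $u+\Gamma Vu$ agree on $\partial B$, together with their gradients. \qed

\subsection{Failure of the necessary condition}

\begin{lemma}\label{LemJet}
Let $V_0\in X$ be supported in $\{|x|\leq\rho\}$, $\rho<1$. Suppose that $(\Gamma t^-_{V_0}e_\eta)(y)\neq0$ for some $\eta\in M$. Then for any $N$ there is $u^0\in(1+G^-V_0)^{-1}\mathcal P$ such that $u^0(y)=1$ and $w^0=u^0+\Gamma V_0u^0$ is $O(|x-y|^N)$ near $y$.
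\end{lemma}

Proof. We have $u^0=u_0-G^-V_0u^0$ and $w^0=u_0+G^+V_0u^0$, where $u_0\in\mathcal P$. In particular $(\Delta+\lambda)w^0=0$ near $y$. If the assertion fails, linear algebra provides a polynomial $p$ such that
$$
u^0(y)=\big(p(-i\nabla)w^0\big)(y)
$$
for all $u_0=e_\eta$, $\eta\in M$. By analyticity, this extends to $\eta\in Q$.

The functions $u^0-e_\eta$ and $w^0-e_\eta$, with their derivatives at $y$, are $O(e^{\rho|\im\eta|})$. Hence
$$
|p(\eta)-1|\leq Ce^{\rho|\im\eta|+y\cdot\im\eta},\qquad\eta\in Q.
$$
Consider a complex line in $Q$ whose direction $\theta$ has $\im\theta$ close to $-y$. The polynomial $p-1$ decays along a ray of this line, so it vanishes on the line. Such lines fill an open subset of $Q$. Thus $p-1$ is divisible by $\eta\cdot\eta-\lambda$, and $u^0(y)=w^0(y)$ for all $u_0$. This contradicts the assumption. \qed

\begin{lemma}\label{LemNowhere}
Each $E_k$ is nowhere dense in $X$.
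\end{lemma}

Proof. For fixed $\eta$, the function $V\mapsto(\Gamma t_V^-e_\eta)(y)$ is real analytic on $X$, and its differential at $0$ is nonzero. Hence the potentials $V_0$ of Lemma \ref{LemJet} are dense. Fix such a $V_0$ and an integer $m$. We approximate $V_0$ in $C^m$ by potentials outside $E_k$.

Take $K>m+3$, and $\phi\in C_0^\infty(\{|x|<1/10\})$ with $\phi\geq0$ and $\int\phi=1$. Put
$$
V=V_0+q,\qquad q(x)=\tau t^3\phi\big(t(x-y_t)\big),\qquad\tau=t^{-K},\qquad y_t=(1-2/t)y.
$$
Then $V\in X$, and $V\to V_0$ in $C^m$ as $t\to\infty$. Take $u^0=(1+G^-V_0)^{-1}u_0$ from Lemma \ref{LemJet} with $N\geq2K$, and let $u=(1+G^-V)^{-1}u_0$. Then $u\to u^0$ uniformly on $\overline B$. For large $t$ we have $|\zeta_t||x-y_t|\leq1/5$ on $\supp q$. Since $u^0(y)=1$, it follows that
\begin{equation}\label{lower}
|\langle e_{-\zeta_t},Vu\rangle|\geq c\tau e^t-Ce^{\rho t}\geq c\tau e^t/2.
\end{equation}

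On the other hand,
$$
u+\Gamma Vu=w^0+G^+(qu)+G^+V_0(u-u^0).
$$
On $\partial B$ we have $1-y\cdot x=|x-y|^2/2$, so that $\|w^0\|_t\leq Ct^{1-N/2}\leq Ct\tau$. Next, $(1+G^-V_0)(u-u^0)=-G^-(qu)$, which is $O(\tau)$ on $\supp V_0$. Hence $V_0(u-u^0)=O(\tau)$. On $\partial B$, the last two terms are therefore $O(\tau|x-y_t|^{-1})$, and their gradients are $O(\tau|x-y_t|^{-2})$. Integrating over the sphere, we get
$$
\|u+\Gamma Vu\|_t\leq C\tau t\sqrt{\log t}.
$$
The right-hand side of (\ref{necessary}) is thus $o(\tau e^t)$. In view of (\ref{lower}), $V\notin E_k$ for large $t$. \qed

\subsection{Proof of Theorem \ref{ThmGeneric}}
If $0\neq V\geq0$, then $A_{\epsilon V}/\epsilon$ tends, as $\epsilon\to0$, to a compact, injective, positive operator. Hence (\ref{twoeig}) holds for $\epsilon V$ when $\epsilon\neq0$ is small. By analyticity, (\ref{twoeig}) holds on an open dense subset of $X$.

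Let $D$ be a countable dense subset of $M$. Consider the $V\in X\setminus\bigcup_kE_k$ which satisfy (\ref{twoeig}) and the conclusion of Theorem \ref{ThmPrime} for all $\eta\in D$. They form a residual set.

Let $V$ be in this set, and suppose $|A_W|\sim|A_V|$. One of the two alternatives of Lemma \ref{LemDiv} holds on a subset of $D$ which is dense in some open subset of $M$. By Lemmas \ref{LemUnit} and \ref{LemConst},
$$
A_W=e^{-ia\cdot(\xi-\eta)}A_V\qquad\text{or}\qquad A_W=-e^{-ia\cdot(\xi-\eta)}\overline{A_V}.
$$
Together with (\ref{withphase}), this proves (2).

For (1), translate $W$ so that $\supp W\subset\overline B$. Then $|A_W(\xi,\eta)|\leq Ce^{|\im\xi|}$ for $\eta\in M$. If the second alternative held, Theorem \ref{ThmPrime} would give $a=0$. By Lemma \ref{LemConst} (2), $W(-\,\cdot)$ would have the S-matrix $S_V^{-1}$. This contradicts Lemma \ref{LemCarleman}. \qed

\section{Deformations and radial potentials}

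\subsection{Proof of Theorem \ref{ThmRadial} (1)}
By (\ref{withphase}), we may assume that $A_{V_0}\neq0$. By (\ref{product}), the zeros of every $A_{V_s}$ lie in the zero set $Z$ of $A_{V_0}\overline{A_{V_0}}$. The multiplicity of $A_{V_s}$ along a component of $Z$ is its winding number on a small fixed circle disjoint from $Z$. Hence it is independent of $s$. By Lemma \ref{LemUnit},
$$
A_{V_s}=b(s)e^{-ia(s)\cdot(\xi-\eta)}A_{V_0},\qquad|b(s)|=1.
$$
Let $T(s)$ be the integral of $A_{V_s}(\xi,\xi)$ over $M$, so that $T(s)=b(s)T(0)$. By unitarity, $\im T(s)$ is a fixed nonzero multiple of $\iint|A_{V_s}|^2$. Thus it is nonzero and independent of $s$. It follows that $b(s)$ is continuous and takes at most two values. Therefore $b(s)=1$, and (\ref{withphase}) completes the proof. \qed

\subsection{Complex angular momentum}
We scale so that $\lambda=1$, and use Regge's interpolation of the phase shifts (see \cite{Lo}). We need the following classical fact.

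\begin{lemma}\label{LemCarlson}
Let $F$ be holomorphic and polynomially bounded in $\re\nu\geq1/4$, and let $s\geq1/2$. If $n^{-1}\log|F(n+s)|\to-\infty$ as the integer $n$ tends to $\infty$, then $F=0$.
\end{lemma}

Proof. After dividing $F$ by a power of $\nu+1$, we can write $F(\nu)=\int_0^1x^{\nu-1}\phi(x)dx$ for $\re\nu>1/4$, where $\phi$ is continuous and $O(x^{-1/4})$. By the assumption,
$$
\sum_{n\geq0}F(n+s)z^n=\int_0^1\frac{x^{s-1}\phi(x)}{1-zx}\,dx
$$
is entire. Its jump across $(1,\infty)$ vanishes, so $\phi=0$. \qed

\medskip
Let $V\neq0$ be radial and supported in $\{r\leq R\}$. For $\re\nu\geq1/4$, let $\varphi(r,\nu)$ solve the Volterra equation
$$
\varphi(r)=r^\nu+\frac1{2\nu}\int_0^r\Big(\big(\tfrac rs\big)^\nu-\big(\tfrac sr\big)^\nu\Big)\big(V(s)-1\big)\varphi(s)\,s\,ds.
$$
It is holomorphic in $\nu$. For $r\leq R$, we have $r^{-\nu}\varphi=1+O(1/|\nu|)$ and $r^{1-\nu}\varphi'=\nu+O(1)$. For $\nu=l+1/2$, $r^{-1/2}\varphi$ is the regular radial solution of angular momentum $l$. For the zero potential, $\varphi$ reduces to
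$$
j(r,\nu)=2^\nu\,\Gamma(1+\nu)J_\nu(r)=\sum_{m\geq0}\frac{(-1)^mr^{\nu+2m}}{4^mm!\,(1+\nu)\cdots(m+\nu)}.
$$
In this section $\Gamma$ denotes Euler's function. Put $[f,g]=r(fg'-f'g)|_{r=R}$ and
$$
\alpha_V(\nu)=[\varphi(\cdot,\nu),j(\cdot,-\nu)],\qquad\beta_V(\nu)=R^{-2\nu}[\varphi(\cdot,\nu),j(\cdot,\nu)].
$$
Then $\beta_V$ is holomorphic and bounded. The function $\alpha_V$ is meromorphic, and $\alpha_V=-2\nu+O(1)$ at distance at least $1/8$ from the integers.

The series shows that $j(r,-\nu)$ has a simple pole at each positive integer $n$, with residue $j(r,n)/(4^nn!(n-1)!)$. Hence
\begin{equation}\label{residue}
\mathop{\rm Res}_{\nu=n}\alpha_V=\frac{(R/2)^{2n}}{n!\,(n-1)!}\,\beta_V(n).
\end{equation}
For $r\geq R$ and $\nu=l+1/2$, $\varphi$ is a multiple of $\alpha_Vj(r,\nu)-R^{2\nu}\beta_Vj(r,-\nu)$. The phase shifts $\delta_l$ are therefore given by
\begin{equation}\label{phase}
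\tan\delta_l=-\frac{\pi(R/2)^{2\nu}}{\Gamma(\nu)\Gamma(1+\nu)}\,\frac{\beta_V(\nu)}{\alpha_V(\nu)},\qquad\nu=l+\tfrac12.
\end{equation}
By (\ref{withphase}), $\beta_V$ is not identically zero.

With the Legendre polynomials $P_l$, we have $A_V=-4\pi(D_V+iI_V)(\xi\cdot\eta)$, where
$$
D_V=\sum_l(2l+1)\sin\delta_l\cos\delta_l\,P_l,\qquad I_V=\sum_l(2l+1)\sin^2\delta_l\,P_l.
$$

\begin{lemma}\label{LemOrder}
The entire functions $D_V$ and $I_V$ have orders $1/2$ and $1/4$, respectively.
\end{lemma}

Proof. By (\ref{phase}), $\log(1/|\sin\delta_l|)\geq2l\log l-Cl$. By Lemma \ref{LemCarlson} applied to $\beta_V$, we also have $\log(1/|\sin\delta_l|)\leq2l\log l+Cl$ for infinitely many $l$. The order of $\sum a_lP_l$ is $\limsup l\log l/\log(1/|a_l|)$, and the lemma follows. \qed

\begin{lemma}\label{LemSign}
Two nonzero radial potentials $V,W$ satisfying {\rm (A)} cannot have $A_W=-\overline{A_V}$.
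\end{lemma}

Proof. Suppose they do, and use the same $R$ for both. Their phase shifts are opposite modulo $\pi$. By (\ref{phase}), $\alpha_V\beta_W+\alpha_W\beta_V$ vanishes at every point $l+1/2$. Therefore
$$
F(\nu)=\big(\alpha_V\beta_W+\alpha_W\beta_V\big)(\nu)\,\tan\pi\nu
$$
is holomorphic in $\re\nu\geq1/4$. It is polynomially bounded outside the discs of radius $1/8$ about the points of $\frac12{\bf Z}$, and inside them by the maximum principle. By (\ref{residue}),
$$
F(n)=\frac{2\pi(R/2)^{2n}}{n!\,(n-1)!}\,\beta_V(n)\beta_W(n),\qquad n=1,2,\dots.
$$
Lemma \ref{LemCarlson} gives $F=0$. Thus $\beta_V\beta_W$ vanishes at the positive integers. By the same lemma it vanishes identically, which is a contradiction. \qed

\subsection{Proof of Theorem \ref{ThmRadial} (2)}
By (\ref{withphase}), we may assume that $V$ and $W$ are nonzero. Translate $W$ so that $\int xW(x)^2dx=0$.

We first show that $W$ is radial. By (\ref{product}), $|A_{W\circ O}|$ is independent of the rotation $O\in SO(3)$. The proof of part (1) used only the continuity of the amplitudes in the parameter, locally uniformly on $Q\times Q$. It therefore applies to $W\circ O$ along a path of rotations, and shows that $W\circ O$ is a translate of $W$. By our normalization, $W\circ O=W$.

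Now (\ref{product}) reads
$$
(D_W-\kappa D_V)(D_W+\kappa D_V)=\kappa^2I_V^2-I_W^2.
$$
Suppose that the right-hand side is not identically zero. By Lemma \ref{LemOrder}, each factor on the left has order less than $1$, and its zeros have exponent of convergence at most $1/4$. By Hadamard's theorem, both factors have order at most $1/4$. Then so does $D_V$, contrary to Lemma \ref{LemOrder}.

Hence $D_W=\pm\kappa D_V$. Moreover $I_W=\kappa I_V$, since both functions have non-negative Legendre coefficients. For each $l$, this gives both $\sin^2\delta_l^W=\kappa\sin^2\delta_l^V$ and $|\sin\delta_l^W|=\kappa|\sin\delta_l^V|$. Thus $\kappa=1$. Lemma \ref{LemSign} excludes the minus sign. Therefore $A_W=A_V$, and $W=V$ by (\ref{withphase}). \qed

\end{document}
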